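\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{a4wide}

\newcommand{\mG}{\mathcal{G}}
\newcommand{\mF}{\mathcal{F}}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\mI}{\mathcal{I}}
\newcommand{\mJ}{\mathcal{J}}
\newcommand{\mL}{\mathcal{L}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\mP}{\mathcal{P}}
\newcommand{\ite}{\smallskip\noindent$\bullet$~}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\newtheorem{lem}[thm]{Lemma}

\title{The second term in the growth rate\\ of a minor-closed class of graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $g_n$ count the labelled $n$-vertex graphs in an infinite proper
minor-closed class, and let $\log_k$ denote the $k$-fold logarithm. We prove
that $(g_n/n!)^{1/n}=\gamma+O(1/\log_k n)$ for some $\gamma$ and $k$, and that
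no single $k$ works for all classes. If the class excludes a forest, as every
class with $\gamma<e$ does, we determine the form of the error term:
$(g_n/n!)^{1/n}-\gamma\sim c\,(\log_k n)^{-1/d}$, where $c>0$, and $k\ge0$ and
$d\ge1$ are integers. In particular, this describes all the growth rates in the
almost-factorial range of Bernardi, Noy and Welsh. We also show that other
error terms appear when no forest is excluded.
\end{abstract}

\section{Introduction}

Scheinerman and Zito \cite{SZ} found that the growth rates of hereditary
classes of graphs fall into a few separated ranges, and Balogh, Bollob\'as and
Weinreich \cite{BBW} refined these ranges. For minor-closed classes, Bernardi,
Noy and Welsh obtained the following classification. Its first upper bound is
due to Norine, Seymour, Thomas and Wollan \cite{NSTW}, and we have merged its
four lowest ranges.

\begin{thm}[Bernardi, Noy and Welsh \cite{BNW}]\label{th:BNW}
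Let $\mG$ be an infinite proper minor-closed class, with $g_n$ graphs on the
vertex set $\{1,\dots,n\}$.
\begin{enumerate}
\item If every path is in $\mG$, then $n!\le g_n\le c^n n!$ for some $c$.
\item Otherwise, if every star forest is in $\mG$, then
$B(n)\le g_n\le o(1)^n\,n!$, where $B(n)$ is the Bell number.
\item In the remaining cases, $g_n=n^{(1-1/d)n}e^{O(n)}$ for an integer $d\ge1$.
\end{enumerate}
\end{thm}

In the second range, called almost-factorial, the two bounds differ by a
superexponential factor. In the first range, attention has centred on the growth
constant $\gamma=\limsup(g_n/n!)^{1/n}$. It is a true limit when the excluded
minors are 2-connected \cite{MSW}, and its possible values up to about
$2.25159$ are listed in \cite{BNW2}. The factor $g_n/(\gamma^nn!)$ has been
computed for many classes with explicit generating functions; see for instance
\cite{GNR}, and \cite{PW2} for path-width two. The work closest to ours is that
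of Bousquet-M\'elou and Weller \cite{BW}, who analyse a catalogue of classes
whose excluded minors are not 2-connected, as a first step towards a
classification. Iterated logarithms appear in the unlabelled growth of
$\omega$-categorical structures \cite{Br}, and slow labelled growth of these
structures and of hereditary classes is studied in \cite{BBH}. The case
$\gamma=0$ of our results is close in spirit to those two papers.

We study the difference $(g_n/n!)^{1/n}-\gamma$. We list its possible orders for
all classes that exclude a forest, and give an optimal upper bound for all proper
minor-closed classes. Section~\ref{sec:class} states the results and reduces
them to estimates on generating functions, which are proved in
Sections~\ref{sec:all}--\ref{sec:forest}. Section~\ref{sec:ex} contains the
examples showing sharpness, and Section~\ref{sec:open} some open problems.

We now fix the notation. Graphs are simple and labelled. For a class $\mF$, we
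write $\mF_n$ for its members on $\{1,\dots,n\}$ and
$F(z)=\sum_n|\mF_n|z^n/n!$ for its generating function. Throughout, $\mG$ is a
proper minor-closed class with graphs of every size, and
\[
a_n=g_n/n!,\qquad \gamma_n=a_n^{1/n},\qquad \gamma=\limsup\gamma_n .
\]
By Theorem~\ref{th:BNW}, either $\gamma=0$ or $1\le\gamma<\infty$. The $k$-fold
iterates of $\log$ and $\exp$ are $\log_k$ and $\exp_k$, so $\log_0n=n$. A
nonempty vertex set $B$ is \emph{connected} if it induces a connected graph. Its
set of outside neighbours is $N(B)$, and $N[B]=B\cup N(B)$. A \emph{row} is a
sequence of disjoint connected sets, each adjacent to the next.

\section{A finer classification}\label{sec:class}

\begin{thm}\label{th:main}
If some forest is not in $\mG$, there are integers $k\ge0$, $d\ge1$ and a real
$c>0$ such that
\[
\Big(\frac{g_n}{n!}\Big)^{1/n}=\gamma+\frac{c+o(1)}{(\log_kn)^{1/d}} .
\]
If $\gamma>0$, then $(k,d)\ne(0,1)$.
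\end{thm}

\begin{thm}\label{th:all}
For every $\mG$ there is an integer $k$ such that
\[
\gamma-O(n^{-1/3}\log n)\le\Big(\frac{g_n}{n!}\Big)^{1/n}
\le\gamma+O(1/\log_kn).
\]
\end{thm}

\begin{thm}\label{th:sharp}
\begin{enumerate}
\item In Theorem~\ref{th:main}, every pair $(k,d)$ occurs with $\gamma=0$, and
every pair except $(0,1)$ occurs with $\gamma=1$. Hence no fixed $k$ suffices in
Theorem~\ref{th:all}.
\item There is a class with $\gamma=2e$ and
$\gamma_n-\gamma=\exp(-\Theta(\sqrt{\log n}))$. Hence the hypothesis of
Theorem~\ref{th:main} cannot be dropped.
\end{enumerate}
\end{thm}

\paragraph{Remarks.}
Forests have growth constant $e$, so Theorem~\ref{th:main} covers every class
with $\gamma<e$. The almost-factorial range is the case $\gamma=0$, $k\ge1$,
where we obtain
\[
g_n=(c+o(1))^n\,n!\,(\log_kn)^{-n/d}.
\]
For $\gamma=0$ and $k=0$, the factor $e^{O(n)}$ in Theorem~\ref{th:BNW} becomes
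$(c'+o(1))^n$. For $\gamma>0$ we obtain
\[
g_n=\gamma^n\,n!\,\exp\big((c/\gamma+o(1))\,n\,(\log_kn)^{-1/d}\big).
\]
The lower bound in Theorem~\ref{th:all} implies that $\gamma_n$ converges, as
conjectured in \cite{BNW}. That part is a short separator argument; the
substance of the theorem is the upper bound. Table~\ref{tab} gives some
examples.

\begin{table}[htb]
\centering
\begin{tabular}{|l|c|c|}
\hline
Class & $\gamma$ & $\gamma_n-\gamma\sim$\\ \hline
Matchings & $0$ & $\sqrt{e/n}$\\
Star forests & $0$ & $1/\log n$\\
Forests whose trees have radius at most $k$ ($k\ge1$) & $0$ & $1/\log_kn$\\
Path forests & $1$ & $\sqrt{2/n}$\\
Forests of subdivided stars & $1$ & $1/\log n$\\ \hline
\end{tabular}
\caption{Some instances of Theorem~\ref{th:main}.}\label{tab}
\end{table}

Besides Theorem~\ref{th:BNW}, we use the following known results.
\begin{itemize}
\item[(T1)] There are integers $\kappa,h\ge1$ such that $K_{h,h}\notin\mG$ and
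every graph in $\mG_n$ has at most $\kappa n$ edges \cite{Ma}. By degeneracy, it
has $O(n)$ cliques.

\item[(T2)] For large $m$, every graph in $\mG_n$ is a union of induced
subgraphs with at most $m$ vertices each, whose sizes add up to
$n+O(n/\sqrt m)$. This is the separator theorem of \cite{AST}, applied
recursively as in \cite{Fr}.

\item[(T3)] In a \emph{coloured graph}, each vertex carries a subset of a fixed
finite set of colours. When taking minors we may erase colours, and a contracted
edge receives the colours of both ends. A minor-closed class of coloured graphs
has finitely many excluded minors \cite{RS23}, so it is definable in monadic
second-order logic (MSO).

\item[(T4)] Fix an MSO property of coloured graphs, possibly with marked edges.
The graphs with a list of \emph{terminals} of bounded length fall into finitely
many \emph{types}. The type determines the property and the graph induced on the
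terminals. When graphs are glued by identifying terminals or joining them by
edges, the type of the result depends only on the types of the constituents
\cite{CE}.

\item[(T5)] Let $S$ be a vertex set in a graph with no row of $L$ sets all
meeting $S$. Then all of $S$ can be removed in $\binom L2$ rounds, each of which
deletes at most one vertex from each component of the current graph. This is the
bound on $\mathrm{td}(G,S)$ of Hodor, La, Micek and Rambaud \cite{HLMR}.

\item[(T6)] A minor-closed class excluding a forest has bounded path-width
\cite{RS1}. The vertices of a graph of path-width at most $r$ can be ordered so
that at most $r$ vertices of any initial segment have a neighbour outside it
\cite{Ki}.
\end{itemize}

To treat $\gamma=0$ and $\gamma>0$ together, we put
\[
z_t=\frac1{\gamma+1/t},\qquad \hat F(t)=F(z_t),
\]
and let $t\to\infty$. Since $z_{t+1}/z_t\ge1+\Omega(t^{-2})$, marking a fixed
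number $p$ of vertices costs little:
\begin{equation}\label{eq:mark}
\sum_n n^p\,|\mF_n|\,z_t^n/n!\le t^{O(1)}\hat F(t+1).
\end{equation}
Our two estimates on generating functions are the following.

\begin{prop}\label{pr:all}
If $\gamma>0$, there is $k$ such that $\hat G(t)\le\exp_k(t)$ for large $t$.
\end{prop}

\begin{prop}\label{pr:forest}
If some forest is not in $\mG$, then $\log_{k+1}\hat G(t)\sim at^d$ for some
integers $k\ge0$, $d\ge1$ and some $a>0$.
\end{prop}

Three lemmas take us from these to the coefficients.

\begin{lem}\label{lem:mono}
Let $0<\delta\le1/3$. Uniformly for $N\ge n^{1+\delta}$, we have
$\log\gamma_N\le\log\gamma_n+O(n^{-\delta}\log n)$.
\end{lem}

\begin{proof}
Suppose first that $N\le n^4$. Apply (T2) with $m=\lceil n^{2/3}\rceil$ to a
graph in $\mG_N$. Group the subgraphs greedily, and pad each group to exactly
$n$ vertices. The graph becomes a union of $q$ induced subgraphs of size $n$,
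where $qn=N(1+O(n^{-\delta}))$ and $q$ can be taken the same for all graphs. At
most $N!\,(qnN)^{qn-N}$ sequences of length $qn$ cover $\{1,\dots,N\}$, and
each $q$-tuple of $n$-sets comes from $(n!)^q$ of them. Hence
$a_N\le(qnN)^{qn-N}a_n^q$. The claim follows because
$|\log\gamma_n|=O(\log n)$. For larger $N$, pass through $n^2,n^4,n^8,\dots$
and add the errors.
\end{proof}

\begin{lem}\label{lem:transfer}
Let $0<\delta\le1/3$, and let $t=t(n)\to\infty$ with $t=n^{o(1)}$.
\begin{enumerate}
\item If $\log\hat G(t)\le n^{1-\delta}$, then $\gamma_n\le\gamma+(1+o(1))/t$.
\item If $\log\hat G(t)\ge n^{1+2\delta}$, then $\gamma_n\ge\gamma+(1-o(1))/t$.
\end{enumerate}
\end{lem}

\begin{proof}
The first part follows from $a_nz_t^n\le\hat G(t)$. In the second, the terms of
$\hat G(t)$ of index less than $n^{1+\delta}$ sum to
$\exp(O(n^{1+\delta}\log t))=o(\hat G(t))$. So $a_Nz_t^N\ge N^{-2}$ for some
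$N\ge n^{1+\delta}$, and Lemma~\ref{lem:mono} applies.
\end{proof}

\begin{lem}\label{lem:zero}
Suppose that $\mG$ has bounded path-width and $\log\hat G(t)\sim at^d$. If
$\gamma=0$, then $\gamma_n\sim(ead/n)^{1/d}$. If $\gamma>0$, then
$\gamma_n-\gamma\sim(1+1/d)(ad\gamma/n)^{1/(d+1)}$.
\end{lem}

\begin{proof}
Let $r$ bound the path-width. Cutting the order of (T6) after $n$ vertices, and
keeping $r$ of them with the rest, gives
\begin{equation}\label{eq:split}
a_N\le N^{2r}a_n\,a_{N-n+r}\qquad(r\le n\le N).
\end{equation}
Put $\nu=adt^d(1+\gamma t)$. For fixed $\lambda>0$ we have
$\nu\log(z_{\lambda t}/z_t)=(d\psi(\lambda)+o(1))at^d$, where
$\psi(\lambda)=\log\lambda$ if $\gamma=0$, and $\psi(\lambda)=1-1/\lambda$
otherwise. Consider the terms of $\hat G(t)$ of index at most $\beta\nu$ (when
$\beta<1$) or at least $\beta\nu$ (when $\beta>1$). By comparison with
$\hat G(\lambda t)$, their sum is at most $\exp((\varphi(\beta)+o(1))at^d)$,
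where
\[
\varphi(\beta)=\min_\lambda\big(\lambda^d-\beta d\psi(\lambda)\big)=
\begin{cases}\beta-\beta\log\beta&\text{if }\gamma=0,\\
(d+1)\beta^{d/(d+1)}-d\beta&\text{if }\gamma>0.\end{cases}
\]
Note that $\varphi(\beta)<1$ for $\beta\ne1$, and $\varphi(\beta)\to0$ as
$\beta\to0$.

Fix a small $\delta>0$ and define $t$ by $n=(1-\delta)\nu$. Some
$N\in[n,(1+\delta)\nu]$ then satisfies $\log(a_Nz_t^N)\sim at^d$. As
$N-n+r\le3\delta\nu$, inequality \eqref{eq:split} yields
\[
(1-\varphi(3\delta)-o(1))\,at^d\le\log(a_nz_t^n)\le(1+o(1))\,at^d .
\]
Letting $\delta\to0$ slowly, we find $t$ with $\nu\sim n$ and
$\gamma_n=(\gamma+1/t)\exp\big(\frac{1+o(1)}{d(1+\gamma t)}\big)$. Both formulas
follow.
\end{proof}

\begin{proof}[Proof of Theorems \ref{th:main} and \ref{th:all}]
Take $k,d,a$ from Proposition~\ref{pr:forest}. If $k=0$, use
Lemma~\ref{lem:zero}. If $k\ge1$, use Lemma~\ref{lem:transfer} with
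$at^d=(1\pm\epsilon)\log_kn$ and $\delta=\epsilon/4$. Letting $\epsilon\to0$
gives $\gamma_n-\gamma\sim(a/\log_kn)^{1/d}$. This proves Theorem~\ref{th:main},
and hence Theorem~\ref{th:all} for $\gamma=0$.

For $\gamma>0$, the lower bound in Theorem~\ref{th:all} is
Lemma~\ref{lem:mono} with $N\to\infty$. The upper bound follows from
Proposition~\ref{pr:all} and Lemma~\ref{lem:transfer} with $t=\log_kn$.
\end{proof}

\section{A bound for every class}\label{sec:all}

We first isolate the graphs that can be repeated along a path. Repeated pieces
with common vertices play a similar role in the work of Eppstein \cite{Ep} and
of Kapadia and Norin \cite{KN} on edge densities.

A \emph{link} $(Q,Z,u,v)$ is a graph $Q$ with an ordered set $Z$ of fewer than
$h$ vertices, such that $Q-Z$ is connected and contains $u$ and $v$ (possibly
equal). The \emph{chain} of a sequence of links with the same $|Z|$ is obtained
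by identifying the sets $Z$ and adding the edges $v_iu_{i+1}$. The chain of a
subsequence is a minor of it.

We take types with respect to membership in $\mG$, with terminals $Z,u,v$. A
type is \emph{unbounded} if all chains of links of that type lie in $\mG$. As
there are finitely many types, there is $q_0$ such that a type is unbounded as
soon as one chain of $q_0$ of its links lies in $\mG$. A graph is
\emph{chainable} if it underlies a link of unbounded type.

\begin{lem}\label{lem:chain}
There are $O(\gamma^nn!)$ chainable graphs of size $n$.
\end{lem}

\begin{proof}
Fix an unbounded type, and let $\ell_n$ count its links with $Q-Z$ on
$\{1,\dots,n\}$. A chain of $q$ such links, together with $Z,u_1,v_q$,
determines the links. Indeed, after deleting $Z$, the edge $v_iu_{i+1}$ is the
only bridge separating $u_1$ from $v_q$ with $in$ vertices on the side of
$u_1$. Thus $(qn)!\,(\ell_n/n!)^q\le(qn)^2g_{qn+|Z|}$. Letting $q\to\infty$
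gives $\ell_n\le\gamma^nn!$. Now choose the labels of $Z$ and sum over the
types.
\end{proof}

A connected set $B$ in a graph $H$ is \emph{good} if $H[N[B]]$ is chainable, and
\emph{bad} otherwise. Consider the good sets with a prescribed neighbourhood of
size $y$, counted with all their incident edges. By Lemma~\ref{lem:chain}, their
generating function is bounded termwise by
\begin{equation}\label{eq:good}
O(\gamma^y)\sum_{j\ge1}(j+y)^y(\gamma z)^j .
\end{equation}
For bounded $y$, this is $O(t^{y+1})$ at $z=z_t$.

\begin{lem}\label{lem:row}
There is $L$ such that no graph in $\mG$ has a row of $L$ sets each containing a
bad set.
\end{lem}

\begin{proof}
Suppose that $H\in\mG$ has a very long row $(V_i)$ with bad sets
$B_i\subseteq V_i$.

\ite \emph{We may assume that $N(B_i)$ meets no $V_j$ with $j\ne i$.} Colour a
triple $i<j<l$ according to whether $N(B_i)$ meets $V_j\cup\dots\cup V_l$, and
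whether $N(B_l)$ meets $V_i\cup\dots\cup V_j$. Ramsey's theorem gives a large
homogeneous set $i_1<\dots<i_M$. On it both answers are negative, since otherwise
$h$ bad sets and $h$ disjoint stretches of the row form a $K_{h,h}$ minor. For
odd $s$ with $3\le s\le M-2$, take the union of the $V_j$ with
$i_{s-1}\le j<i_{s+1}$, with the bad set $B_{i_s}$. These unions form the
required row.

\ite Let $Y_i=N(B_i)\setminus V_i$, a set disjoint from the row. \emph{There is
a set $Z$ with $|Z|<h$, and there are many indices $i$, such that
$Z\subseteq Y_i$ and the sets $Y_i\setminus Z$ are disjoint.} (This is a form of
the scattered-set property of \cite{ADK}.) Start with $Z=\emptyset$, and let $M$
be the current number of indices. While some vertex outside $Z$ lies in at least
$M^{1/4}$ of the $Y_i$, add it to $Z$ and keep only those indices. Since
$K_{h,h}\notin\mG$, this stops with $|Z|<h$ and $M$ still large.

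Choose a maximal collection of distinct pairs $\{i,j\}$ with distinct witnesses
in $(Y_i\cap Y_j)\setminus Z$. These pairs are the edges of a minor of $H$ on $M$
vertices, so there are at most $\kappa M$ witnesses. Any two intersecting sets
$Y_i\setminus Z$ share a witness. Hence at most $\kappa M^{3/2}$ pairs
intersect, and Tur\'an's theorem gives $\Omega(M^{1/2})$ disjoint sets.

\ite Merge the discarded sets of the row into their neighbours, and add
$Y_i\setminus Z$ to $V_i$. Contract the vertices of $V_i\setminus N[B_i]$ into
$N[B_i]\setminus Z$, and delete what is superfluous. We obtain as a minor a long
chain of links on the graphs $H[N[B_i]]$. Some $q_0$ of these links have the same
type, which is therefore unbounded. This contradicts the badness of the $B_i$.
\end{proof}

For the rest of this section, $\gamma\ge1$. Put $D=\binom L2$ and
$m=\lceil t^{4\kappa+6}\rceil$. Let $\mH$ be the class of graphs in $\mG$ having
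a set $R$ of at most $Dm$ vertices that meets every bad set of size at most $m$.
Implied constants depend only on $\mG$.

\begin{lem}\label{lem:leaf}
For large $t$ and all $n$, we have
$|\mH_n|\,z_t^n/n!\le\exp\big(O(n/t^2)+t^{O(1)}\big)$.
\end{lem}

\begin{proof}
Apply (T2) to $H\in\mH_n$. Let $X$ consist of $R$ and the vertices lying in more
than one subgraph of the cover. Then $s=|X|=O(\sigma)$, where
$\sigma=n/\sqrt m+m$. Every component $B$ of $H-X$ has $|N[B]|\le m$, and is
therefore good.

Call $B$ \emph{large} if $|N(B)|>2\kappa$, and \emph{small} otherwise.
Contracting the large components and using (T1), we see that there are at most
$s$ of them, and that their neighbourhoods have total size at most $2\kappa s$.

The small components have $O(\sigma)$ distinct neighbourhoods. To see this,
contract them into $X$ one at a time, as long as this creates a new edge on $X$.
There are at most $\kappa s$ steps. The neighbourhoods of the remaining ones are
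then cliques of a graph of $\mG$ on $X$.

Let each large component form a group by itself, and group the small ones by
neighbourhood. There are $q=O(\sigma)$ groups, which can be ordered in $q!$ ways.
Replacing each group by one vertex gives a member of $\mG$ of size $s+q$. Hence
\[
\frac{|\mH_n|\,z_t^n}{n!}\le\sum_{s,q=O(\sigma)}\frac{g_{s+q}\,z_t^s}{s!\,q!}\,
\max\prod_{i=1}^qW_i ,
\]
where $W_i$ is the generating function, at $z_t$, of the possible contents of
the $i$th group, and the maximum is over the contracted graphs that occur. By
\eqref{eq:good}, $W_i\le\exp(O(t^{2\kappa+1}))$ for a group of small components.
For a large component with $y$ neighbours, only the terms with $j+y\le m$ are
needed, so $W_i\le m^{O(y)}$. Finally, $g_{s+q}/(s!\,q!)\le e^{O(\sigma)}$. The
sum is thus at most $\exp(O(\sigma t^{2\kappa+1}))$, as required.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:all}]
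In a graph of $\mG$, take a maximal family of disjoint bad sets of size at most
$m$, and contract each to a vertex. Apply (T5) to these vertices, using
Lemma~\ref{lem:row}. In the original graph this gives $D$ rounds, each deleting
at most $m$ vertices from each component, after which no bad set of size at most
$m$ is left intact.

A component present when $j$ rounds remain has all its neighbours in the list of
vertices deleted from the components that contained it. This list has length at
most $(D-j)m$. Let $F_j$ be the largest value at $z_{t/2}$, over the possible
lengths, of the generating function of such components with their edges to the
list.

When $j=0$, the component and its list induce a member of $\mH$. Since
$z_{t/2}/z_t\le e^{-\Omega(1/t)}$, Lemma~\ref{lem:leaf} gives
\[
F_0\le z_{t/2}^{-Dm}\sum_nn^{Dm}|\mH_n|\,z_{t/2}^n/n!\le\exp(t^{O(1)}).
\]
Describing the vertices deleted in one round and then the resulting components,
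we get $F_{j+1}\le(m+1)2^{Dm^2}\exp(F_j)$. Therefore
$\hat G(t/2)\le\exp(F_D)\le\exp_{D+2}(t^{O(1)})$, and $k=D+3$ works.
\end{proof}

\section{Ideals of moderate growth}\label{sec:mod}

An \emph{ideal} is a class of connected coloured graphs that contains the
connected minors of its members. A class $\mF$ is \emph{moderate} if
$\hat F(t)\le t^{O(1)}$. When $\gamma>0$, it is \emph{negligible} if $F$ has
radius of convergence greater than $1/\gamma$. The next result explains why $d$
is an integer.

\begin{prop}\label{pr:mod}
Let $\gamma>0$, and let $\mI$ be a moderate ideal of bounded path-width. Then
either $\mI$ is negligible, or $\hat I(t)\sim at^d$ for some $a>0$ and some
integer $d\ge1$.
\end{prop}

We start with observations valid for any ideal $\mI$ whose largest path-width is
$r$. Let $\mM$ be the class of all minors of its members, so that
$M\le\exp(I)$. Call a connected set \emph{full} if it induces a graph of
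path-width $r$.
\begin{itemize}
\item[(W1)] In a graph of $\mM$, a family of connected sets without $K$ disjoint
members is met by a set of at most $K(r+1)$ vertices.
\item[(W2)] In a graph of $\mI$, disjoint full sets can be enlarged to a row, and
a vertex outside them is adjacent to at most two of them.
\end{itemize}
Indeed, fix a path decomposition of width at most $r$. The bags meeting a
connected set form an interval, and intervals without $K$ disjoint members can
be pierced by fewer than $K$ points. This gives (W1). A full set contains a whole
bag, which separates the full sets before it from those after it. Enlarging the
full sets to a partition into connected sets therefore gives a row, and (W2)
follows.

For a bounded vertex set $Z$, a \emph{$Z$-piece} is a connected coloured graph
disjoint from $Z$, together with at least one edge to $Z$. We regard adjacency to
each vertex of $Z$ as one more colour. The type of a piece is taken with
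terminals $Z$ and with respect to membership in $\mM$. We refine it to record
which colours occur and whether the piece has path-width less than $r$.

Let $\mJ$ be the ideal generated by some $Z$-pieces, and let $\mJ^Z$ be the class
of its members adjacent to $Z$. A minor model in a connected graph can be
extended to cover all vertices. So a member of $\mJ$ can regain, on one vertex,
any colour of its generator that it has lost. This has the following
consequences.
\begin{itemize}
\item[(W3)] We have $J/2\le J^Z\le J$. If all generators use the same colours,
then a proportion of $\mJ_n$ bounded away from $0$ uses all of these colours.
\end{itemize}

We prove Proposition~\ref{pr:mod} by induction on $r$, for all colour sets at
once. If $r=0$, then $\mI$ is finite, so let $r\ge1$. For $|Z|\le r$, call a
$Z$-piece \emph{repeatable} if $Z$ (uncoloured and independent) together with any
number of copies of the piece lies in $\mM$. This depends only on the type. Hence
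there is $q_1$ such that $q_1$ pieces of one type are repeatable whenever their
union with $Z$ lies in $\mM$.

\begin{claim}\label{cl:rep}
The repeatable pieces form a negligible class.
\end{claim}

\begin{proof}
Let $\mJ$ be generated by one repeatable type, and discard the vertices of $Z$
not adjacent to its pieces. Then $Z$, one fixed piece of this type, and any set
of members of $\mJ^Z$ form a graph in $\mI$. The set is recovered by marking
$r+1$ vertices. By \eqref{eq:mark} and (W3), $\hat J(t)=O(\log t)$. By (W2)
applied to three copies of a piece, $\mJ$ has path-width less than $r$. The
induction hypothesis shows that $\mJ$ is negligible.
\end{proof}

Fix an order as in (T6) for each $C\in\mM_n$. Given $m$, cut it into blocks
$V_1,V_2,\dots$ of $m$ vertices and a shorter last block. Let $A_i$ be the set of
vertices before $V_i$ with a neighbour in $V_i$ or later, so $|A_i|\le r$. For a
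block of size $m$, the \emph{segment} $H_i$ has vertex set $A_i\cup V_i$, and its
edges are those whose later end is in $V_i$. It has at most $rm$ edges, and its
\emph{boundary} is $A_i\cup A_{i+1}$. Segments are edge-disjoint and meet only in
their boundaries. A vertex of $H_i$ outside the boundary has all its edges in
$H_i$.

\begin{claim}\label{cl:seg}
Let $\mF$ be negligible and $\delta>0$. If $m$ is large, the graphs in $\mM$ with
at least $\delta n/m$ segments in $\mF$ form a negligible class. (Here and below,
$n$ is the size of the graph.)
\end{claim}

\begin{proof}
A graph is determined by its blocks, the successive choices of $H_i$ and
$A_{i+1}\subseteq V(H_i)$, and the last block with its edges. As $m\to\infty$,
there are at most $(\gamma+o(1))^mm!$ choices at each step. If $H_i\in\mF$,
there are at most $(\theta\gamma)^mm!$, with $\theta<1$ fixed. The number of
graphs is thus at most $O_m(1)\,2^{n/m}(\gamma+o(1))^n\theta^{\delta n}\,n!$.
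\end{proof}

\begin{claim}\label{cl:deg}
For each $\delta>0$ there is $\Delta$ such that the graphs in $\mM$ with at least
$\delta n$ edges incident with vertices of degree greater than $\Delta$ form a
negligible class.
\end{claim}

\begin{proof}
Let $\mF$ consist of the graphs $H\in\mM$ having a set $Z$, with $|Z|\le r$,
such that the repeatable components of $H-Z$ contain a proportion at least
$\delta/(5r)$ of the vertices. Sets of repeatable pieces form a negligible class
by Claim~\ref{cl:rep}, and the rest of $H$ lies in $\mM$. Hence $\mF$ is
negligible.

\ite Call $H_i$ \emph{exceptional for $u\in A_i$} if there is no set $Z$ with
$u\in Z\subseteq V(H_i)$ and $|Z|\le r$ such that all components of $H_i-Z$
adjacent to $Z$ are repeatable. \emph{The number of segments exceptional for $u$
is bounded by a constant $q_2$ independent of $m$.} Otherwise the sunflower lemma
gives many of them whose boundaries pairwise intersect in the same set $Z$. We
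have $u\in Z$ and $|Z|\le r$. Each of these segments contains a non-repeatable
$Z$-piece. These pieces are disjoint and $q_1$ of them have the same type, a
contradiction.

\ite Fix a large $m$, and consider a large graph as in the statement. It has at
most $2rn/\Delta$ \emph{high} vertices, those of degree greater than $\Delta$.
Discard the last block, the blocks containing a high vertex, and the segments
exceptional for a high vertex. For $\Delta$ large in terms of $m$, this discards
at most $\delta n/2$ edges. So at least $\delta n/(4rm)$ of the remaining segments
each have at least $\delta m/4$ edges incident with high vertices. In such a
segment, some high $u\in A_i$ has at least $\delta m/(4r)$ neighbours. All but at
most $r$ of them lie in repeatable components, so $H_i\in\mF$. Now apply
Claim~\ref{cl:seg}.
\end{proof}

\begin{claim}\label{cl:pack}
Let $\mL$ be a negligible class of connected graphs and $K$ an integer. The graphs
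in $\mM$ without $K$ disjoint connected induced subgraphs outside $\mL$ form a
negligible class.
\end{claim}

\begin{proof}
By (W1), deleting a bounded set $X$ leaves a set of members of $\mL$, and such
sets form a negligible class. By Claim~\ref{cl:deg}, we may assume that at most
$2\delta n$ edges meet $X$. These can be chosen in
$e^{O(\delta\log(1/\delta))n}$ ways. It suffices to take $\delta$ small.
\end{proof}

From now on in this section, $\mL$ is the class of graphs underlying a repeatable
piece with $|Z|=1$. It is a negligible ideal. A connected set is \emph{heavy} if
it induces a graph outside $\mL$; connected supersets of heavy sets are heavy.
There is $p\ge3$ such that, in any graph of $\mM$,
\begin{equation}\label{eq:star}
\text{no connected set is adjacent to $p$ disjoint heavy sets outside it.}
\end{equation}
Otherwise we could contract the connected set to a vertex and find $q_1$ heavy
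pieces of one type.

Given $m$, an edge is a \emph{joint} if it is the only edge between two disjoint
heavy sets $B_1,B_2$, each having at most $m$ vertices and exactly two outgoing
edges. In a set of size at most $m$ with at most two outgoing edges, all degrees
are at most $m+1$. So each vertex lies in $O_m(1)$ connected sets of this kind.
The next claim is a pattern theorem in the style of Kesten \cite{Ke}.

\begin{claim}\label{cl:joint}
For some $m$ and $\eta>0$, the graphs in $\mI$ with fewer than $\eta n$ joints
form a negligible class.
\end{claim}

\begin{proof}
Let $K$ be large in terms of $p$ and $r$. A \emph{site} is a segment that has
$K$ disjoint heavy sets, and no edge incident with a vertex of degree greater
than $\Delta$ in the whole graph. Choose $m$ by Claims~\ref{cl:pack} and
\ref{cl:seg}, and then $\Delta$ by Claim~\ref{cl:deg}, so that outside a
negligible class every $C\in\mI_n$ has at least $n/(4m)$ sites.

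\ite \emph{At each site we can create a joint by deleting edges, without
disconnecting any component of the site.} As $C$ is connected and large, each
component of the site meets its boundary. So some component $Q$ contains at least
$K/(2r)-1$ disjoint heavy sets avoiding the boundary. Take a spanning tree $T$ of
$Q$ in which each of them spans a subtree, and regard these subtrees as single
nodes.

Let $T'$ be the least subtree containing these heavy nodes and the boundary
vertices of $Q$. By \eqref{eq:star}, it has at most $p+2r$ leaves. Removing its
boundary vertices and its nodes of degree other than two leaves $O(p+r)$ paths.
One of these contains two heavy nodes. Split it between them, and add to each half
the branches of $T$ outside $T'$ that hang from it. This gives heavy sets
$B_1,B_2$ avoiding the boundary, each with two outgoing edges in $T$. Delete all
their other outgoing edges.

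\ite Let $\mF_n$ consist of the graphs in $\mI_n$ with at least $n/(4m)$ sites and
fewer than $\eta n$ joints. Operate on $j=\lceil\eta n\rceil$ sites of
$C\in\mF_n$, obtaining $C'\in\mI_n$. The sets defining any new joint contain an
end of a deleted edge, so $C'$ has $O(j)$ joints.

To recover $C$ and the chosen sites from $C'$, first select the $j$ joints that we
created. For each of them, the set $V(Q)$ is connected in $C'$, contains the
joint, and has bounded size and degrees. So it and the deleted edges can be chosen
in $O(1)$ ways. Thus, for large $n$,
\[
|\mF_n|\,(5m\eta)^{-j}\le|\mF_n|\binom{\lceil n/(4m)\rceil}{j}\le c^j\,|\mI_n| ,
\]
with $c$ independent of $\eta$. For small $\eta$ this gives
$|\mF_n|\le2^{-\eta n}|\mI_n|$.
\end{proof}

Fix this $m$. A joint is \emph{loose} if it is not a bridge. Let $\mI^\ell$ be the
class of graphs in $\mI$ with fewer than $\ell$ loose joints.

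\begin{claim}\label{cl:loose}
There is $c_0$ such that $|\mI^\ell_n|\ge(1-c_0/\ell)\,|\mI_n|$ for all $\ell$ and
$n$.
\end{claim}

\begin{proof}
A \emph{tip} is a heavy set with at most $m$ vertices and exactly one outgoing
edge. Removing three or more disjoint tips from a connected graph leaves a
connected set adjacent to all of them. So by \eqref{eq:star}, a graph in $\mI$
has fewer than $p$ disjoint tips. Each vertex lies in $O(1)$ tips, and hence
$O(1)$ vertices lie in tips altogether.

Deleting a loose joint gives a member of $\mI$ in which both of its ends lie in
tips. The average number of loose joints over $\mI_n$ is therefore bounded, and
Markov's inequality applies.
\end{proof}

\begin{claim}\label{cl:mero}
The series $I^\ell(z)$ is meromorphic in a disc of radius greater than $1/\gamma$.
\end{claim}

\begin{proof}
Call a bridge \emph{main} if both of its sides are heavy. Deleting the main
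bridges of $C\in\mI^\ell$ leaves components, called \emph{parts}, which are the
nodes of a tree. Its leaves are heavy, so by \eqref{eq:star} there are fewer than
$p$ of them. In particular, each part meets fewer than $p$ main bridges.

Consider a joint of a part, viewed as a graph by itself, whose defining sets
contain no end of a main bridge. It is a joint of $C$. It is loose, since a joint
that is a bridge is main. So each part has at most $\ell+O(1)$ joints. By
Claim~\ref{cl:joint}, all parts lie in a negligible class $\mP$.

Number the leaves of the tree and suppress its nodes of degree two. There are
finitely many possible results, none with a nontrivial automorphism. Fix an order
and an orientation of the edges of each. A graph with numbered leaves is then
described uniquely by the following data:
\begin{itemize}
\item one of these trees;
\item at each node, a part with one terminal for each incident edge;
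\item on each edge, a possibly empty sequence of parts with two terminals.
\end{itemize}

Conversely, take such data with all parts in $\mP$, and join the parts by marked
edges. By (T3), it is an MSO property that the result lies in $\mI^\ell$ and that
the marked edges are exactly its main bridges. By (T4), this depends only on the
types of the parts at the nodes and of the glued sequences. The type of a sequence
is computed by a finite automaton from the types of its terms. So the sequences of
a given type are counted by a rational function of the series counting the parts
of each type. Those series are analytic in a disc of radius greater than
$1/\gamma$. Summing over the trees and types, and dividing by the number of leaf
numberings, proves the claim.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:mod}]
Suppose that $\mI$ is not negligible, and let $\ell>c_0$. By
Claim~\ref{cl:loose}, $I^\ell$ has radius of convergence $1/\gamma$. By
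Claim~\ref{cl:mero} and Pringsheim's theorem, it has a pole there. Since
$1/\gamma-z_t\sim1/(\gamma^2t)$, we get $\hat I^\ell(t)\sim b_\ell t^{d_\ell}$
with $b_\ell>0$ and $d_\ell$ a positive integer. Now
$(1-c_0/\ell)\hat I\le\hat I^\ell\le\hat I$. So $d_\ell=d$ does not depend on
$\ell$, and letting $\ell\to\infty$ shows that $\hat I(t)/t^d$ has a finite
positive limit.
\end{proof}

\section{Classes excluding a forest}\label{sec:forest}

In this section $\mG$ has bounded path-width, and $\gamma$ may be $0$. Call a
nonnegative nondecreasing function $f(t)$ \emph{regular} if it is bounded, or if
$\log_kf(t)\sim at^d$ for some $a>0$ and integers $k\ge0$, $d\ge1$. Sums,
products and exponentials of regular functions are regular.

For a coloured graph $C$, let $C^+$ be the uncoloured graph obtained by adding one
vertex for each colour, adjacent to the vertices of that colour. An ideal is
\emph{admissible} if $C^+\in\mG$ for all its members $C$.

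\begin{lem}\label{lem:reg}
If $\mI$ is an admissible ideal, then $\hat I$ is regular.
\end{lem}

\begin{proof}
We use induction on the largest path-width $r$ in $\mI$, starting from the empty
ideal.

\ite Let $C\in\mI$. By (W2) and Lemma~\ref{lem:row}, $C$ does not have $L$
disjoint full sets that are bad in $C^+$. By (W1), a nonempty set $X$ of bounded
size meets all the bad full sets. The components of $C-X$ are $X$-pieces. The full
ones are good, and by (W2) there are at most $2|X|$ of them.

\ite Order $X$ and fix the coloured graph on it. Whether $X$ with a set of
$X$-pieces lies in $\mM$ depends only on the number of pieces of each type. The
allowed vectors of multiplicities form a down-set. By Dickson's lemma, membership
depends only on the multiplicities capped at some constant $q_3>2|X|$. The
\emph{profile} of $(C,X)$ consists of the coloured graph on $X$ and the capped
multiplicities. There are finitely many profiles.

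Given a profile that occurs, let $\mJ$ be the ideal generated by the types of
multiplicity $q_3$. Let $\mJ_1,\dots,\mJ_s$ be the ideals generated by the types
of the other non-full components, one for each component. All these ideals are
admissible and have path-width less than $r$. Put
\[
\Phi=\exp(J^X)\,J_1\cdots J_s .
\]
\emph{Summing over the profiles, we have}
\begin{equation}\label{eq:sand}
t^{-O(1)}\hat I(t)\le\sum\hat\Phi(t)\le t^{O(1)}\hat I(t+1).
\end{equation}
The first inequality holds because $X$ and the full components contribute
$t^{O(1)}$, by \eqref{eq:good}.

For the second, fix one pair $(C,X)$ with the given profile. Replace the $i$th of
the $s$ components by any member of $\mJ_i$ using all the colours of its type, and
add any set of members of $\mJ^X$. The result is connected and lies in $\mM$, so
it lies in $\mI$. Marking a bounded number of vertices recovers our choices. The
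inequality now follows from (W3) and \eqref{eq:mark}.

\ite By induction, $\hat J$, the $\hat J_i$ and $\hat J-\hat J^X$ are regular, the
last because $\mJ\setminus\mJ^X$ is an ideal. Since $J/2\le J^X\le J$, it follows
that $\hat J^X$ is regular. Hence $\sum\hat\Phi$ is regular. If
$\log_k\sum\hat\Phi\sim at^d$ with $k\ge1$, then \eqref{eq:sand} gives the same
estimate for $\hat I$. Otherwise $\mI$ is moderate. In that case we apply
Proposition~\ref{pr:mod} if $\gamma>0$, while if $\gamma=0$ the series $I$ is a
polynomial.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:forest}]
Define the profile of a graph in $\mG$ by the capped multiplicities of the types
of its components, with $X$ empty. Let $\mJ$ be generated by the types of
multiplicity $q_3$, and $\mJ_1,\dots,\mJ_s$ by the types of all the other
components. With $\Phi=\exp(J)J_1\cdots J_s$, the same argument gives
\eqref{eq:sand} for $\hat G$. By Lemma~\ref{lem:reg}, $\sum\hat\Phi$ is regular.
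It only remains to show that $\mG$ is not moderate.

If $\gamma=0$, this follows from $G(z)\ge e^z$. Suppose that $\gamma>0$ and $\mG$
is moderate. For each profile we have $\hat J(t)=O(\log t)$, so $\mJ$ is
negligible by Proposition~\ref{pr:mod}. Let $\mL$ be the union of these ideals.
If a graph in $\mG$ has $q_3$ disjoint connected subgraphs of one type, then their
disjoint union is in $\mG$, so they belong to $\mL$. Thus each graph in $\mG$ has
a bounded number of disjoint connected subgraphs outside $\mL$. By
Claim~\ref{cl:pack}, the moderate ideal of connected members of $\mG$ is
negligible. Then so is $\mG$, contrary to the definition of $\gamma$.
\end{proof}

\section{Examples}\label{sec:ex}

\begin{proof}[Proof of Theorem \ref{th:sharp}]
1) Fix $d\ge1$. To obtain $\gamma=0$, let $\mP$ be the class of rooted trees with
at most $d$ vertices. To obtain $\gamma=1$, let $\mP$ consist of the paths rooted
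at one end, with at most $d-1$ extra leaves attached; then
$|\mP_n|=\Theta(n^{d-1}n!)$. In both cases $\hat P(t)=\Theta(t^d)$, and this
remains true if the roots are forgotten.

For $k\ge0$, let $\mG$ be the class of forests whose trees can be rooted so that
every subtree hanging from a vertex of depth $k$ is in $\mP$. The class $\mP$ is
closed under contracting an edge, removing a hanging subtree and passing to a
hanging subtree. So $\mG$ is minor-closed, and it has bounded path-width.

The rooted trees are counted by $T_k$, where $T_0=P$ and $T_{j+1}=z\exp(T_j)$. We
have $G=\exp(C)$, where the series $C$ of unrooted trees satisfies
$C\le T_k\le zC'$. By \eqref{eq:mark} for $k\ge1$, and directly for $k=0$, we get
$\log_{k+1}\hat G(t)=\Theta(t^d)$. By Section~\ref{sec:class}, this realises the
pair $(k,d)$, except that for $\gamma=1$ and $k=0$ it realises $(0,d+1)$.

\medskip
2) A \emph{pseudoforest} is a graph with at most one cycle in each component. A
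\emph{gadget} is a pseudoforest with at most two cycles in all, together with a
\emph{centre} joined to it arbitrarily. A \emph{cluster} consists of a \emph{hub},
a pseudoforest joined arbitrarily to the hub, and any number of gadgets whose
centres may be adjacent to the hub. Let $\mG$ be the class of disjoint unions of
clusters. It has bounded tree-width, so it is proper.

\ite \emph{The class $\mG$ is minor-closed.} Deleting an edge preserves the
description, and so does contracting an edge with an end in a pseudoforest. If we
contract an edge from the hub to a centre, or delete a centre, the pseudoforest of
that gadget joins the pseudoforest of the hub. If we delete the hub, its
pseudoforest and each gadget become clusters by themselves.

\ite Let $F$ and $U$ count the trees and the connected unicyclic graphs. Both
series have radius $1/e$, the value $F(1/e)$ is finite, and
$U(z)\sim\frac14\log\frac1{1-ez}$ (see \cite{FS}). Gadgets with a marked centre
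are counted by
\[
A(z)=z\,e^{F(2z)}\big(1+U(2z)+U(2z)^2/2\big).
\]
The connected ones are counted by the series $A_*$ obtained on replacing $F(2z)$
and $U(2z)$ by $F(2z)-F(z)$ and $U(2z)-U(z)$. We have $G=\exp(C)$, where
\[
C(z)\le z\exp\big(F(2z)+U(2z)+2A(z)\big),\qquad C'(z)\ge\exp(A_*(z)).
\]
The second bound counts a marked hub joined to the centres of a set of connected
gadgets. Hence $\gamma=2e$. Both $\hat A(t)$ and $\hat A_*(t)$ are
$\Theta((\log t)^2)$, so \eqref{eq:mark} gives
$\log\log\hat G(t)=\Theta((\log t)^2)$. Now apply Lemma~\ref{lem:transfer} with
$t=\exp(b\sqrt{\log n})$, for a small and for a large constant $b$.
\end{proof}

\section{Conclusion: open problems}\label{sec:open}

1) For classes containing every forest, we have the bounds of
Theorem~\ref{th:all} but not a list of the possible second terms. Is it always
true that either $|\gamma_n-\gamma|=O(n^{-\epsilon})$ for some $\epsilon>0$, or
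$-\log(\gamma_n-\gamma)\sim c\,(\log_kn)^{1/d}$ for some $c>0$ and integers
$k,d\ge1$? This would be consistent with Theorems~\ref{th:main}
and~\ref{th:sharp}.

\medskip\noindent
2) We do not expect the lower bound in Theorem~\ref{th:all} to be sharp. Does every
proper minor-closed class satisfy $g_n\ge n^{-O(1)}\gamma^nn!$?

\medskip\noindent
3) Which pairs $(k,d)$ occur in Theorem~\ref{th:main} for a given growth constant
$\gamma>1$? Can they be computed from the excluded minors?

\begin{thebibliography}{99}\small

\bibitem{AST} N. Alon, P. Seymour and R. Thomas. A separator theorem for
nonplanar graphs. \emph{J. Amer. Math. Soc.} 3 (1990).

\bibitem{ADK} A. Atserias, A. Dawar and P. Kolaitis. On preservation under
homomorphisms and unions of conjunctive queries. \emph{J. ACM} 53 (2006).

\bibitem{BBW} J. Balogh, B. Bollob\'as and D. Weinreich. The speed of hereditary
properties of graphs. \emph{J. Combin. Theory Ser. B} 79 (2000).

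\bibitem{BNW} O. Bernardi, M. Noy and D. Welsh. On the growth rate of
minor-closed classes of graphs. arXiv:0710.2995.

\bibitem{BNW2} O. Bernardi, M. Noy and D. Welsh. Growth constants of minor-closed
classes of graphs. \emph{J. Combin. Theory Ser. B} 100 (2010).

\bibitem{BBH} B. Bodor, S. Braunfeld and J. E. Hanson. Labelled growth rates of
$\omega$-categorical structures and applications in choiceless set theory.
arXiv:2509.12656.

\bibitem{BW} M. Bousquet-M\'elou and K. Weller. Asymptotic properties of some
minor-closed classes of graphs. arXiv:1303.3836.

\bibitem{Br} S. Braunfeld. Monadic stability and growth rates of
$\omega$-categorical structures. arXiv:1910.04380.

\bibitem{CE} B. Courcelle and J. Engelfriet. \emph{Graph Structure and Monadic
Second-Order Logic}. Cambridge University Press, 2012.

\bibitem{Ep} D. Eppstein. Densities of minor-closed graph families.
\emph{Electron. J. Combin.} 17 (2010), R136.

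\bibitem{FS} P. Flajolet and R. Sedgewick. \emph{Analytic Combinatorics}.
Cambridge University Press, 2009.

\bibitem{Fr} G. N. Frederickson. Fast algorithms for shortest paths in planar
graphs, with applications. \emph{SIAM J. Comput.} 16 (1987).

\bibitem{GNR} O. Gim\'enez, M. Noy and J. Ru\'e. Graph classes with given
3-connected components: asymptotic enumeration and random graphs.
arXiv:0907.0376.

\bibitem{HLMR} J. Hodor, H. La, P. Micek and C. Rambaud. Quickly excluding an
apex-forest. arXiv:2404.17306.

\bibitem{KN} R. Kapadia and S. Norin. Densities of minor-closed graph classes are
rational. arXiv:2009.13482.

\bibitem{Ke} H. Kesten. On the number of self-avoiding walks.
\emph{J. Math. Phys.} 4 (1963).

\bibitem{Ki} N. G. Kinnersley. The vertex separation number of a graph equals its
path-width. \emph{Inform. Process. Lett.} 42 (1992).

\bibitem{Ma} W. Mader. Homomorphieeigenschaften und mittlere Kantendichte von
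Graphen. \emph{Math. Ann.} 174 (1967).

\bibitem{MSW} C. McDiarmid, A. Steger and D. Welsh. Random planar graphs.
\emph{J. Combin. Theory Ser. B} 93 (2005).

\bibitem{NSTW} S. Norine, P. Seymour, R. Thomas and P. Wollan. Proper
minor-closed families are small. \emph{J. Combin. Theory Ser. B} 96 (2006).

\bibitem{RS1} N. Robertson and P. Seymour. Graph minors I. Excluding a forest.
\emph{J. Combin. Theory Ser. B} 35 (1983).

\bibitem{RS23} N. Robertson and P. Seymour. Graph minors XXIII. Nash-Williams'
immersion conjecture. \emph{J. Combin. Theory Ser. B} 100 (2010).

\bibitem{SZ} E. Scheinerman and J. Zito. On the size of hereditary classes of
graphs. \emph{J. Combin. Theory Ser. B} 61 (1994).

\bibitem{PW2} Structure and enumeration of graphs of pathwidth at most two.
Preprint, arXiv:2612.42437.

\end{thebibliography}
\end{document}
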